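\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\ul}{\underline{u}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\arccot}{arccot}
\DeclareMathOperator{\inter}{int}

\begin{document}

\title[Entire solutions and interior regularity for the dHYM equation]{Entire solutions and interior regularity for the supercritical deformed Hermitian Yang--Mills equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Bernstein theorem and an optimal interior regularity theorem for the supercritical deformed Hermitian Yang--Mills equation. An entire solution of quadratic growth which lies above a function satisfying the cone condition is a quadratic polynomial, and on any K\"ahler manifold a weak solution of class $C^{1,\alpha}$, $\alpha>0$, is smooth. The method also applies to the complex Monge--Amp\`ere equation in every dimension. It shows that an entire solution comparable to $1+|z|^2$ is a quadratic polynomial, with no completeness assumption, and that weak solutions of class $C^{1,\alpha}$, $\alpha>1-2/n$, are smooth.
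\end{abstract}
\maketitle

\section{Introduction}

Let $(M,\chi)$ be a K\"ahler manifold of complex dimension $n\geq2$, not necessarily compact, and fix $\theta\in(0,\pi)$. A closed real $(1,1)$-form $\omega$ with eigenvalues $\lambda_1\leq\dots\leq\lambda_n$ relative to $\chi$ solves the supercritical deformed Hermitian Yang--Mills (dHYM) equation if
\begin{equation}\label{dhym}
\sum_{i=1}^n\arccot(\lambda_i)=\theta,
\end{equation}
where $\arccot$ takes values in $(0,\pi)$. It satisfies the cone condition, written $\omega\in\Gamma_{\chi,\theta}$, if $\sum_{i<n}\arccot(\lambda_i)<\theta$. Equation \eqref{dhym} is the case $f=0$ of the twisted equation
\begin{equation}\label{twisted}
\Re(\omega+\sqrt{-1}\chi)^n-\cot(\theta)\,\Im(\omega+\sqrt{-1}\chi)^n=f\chi^n,\qquad\omega\in\Gamma_{\chi,\theta}.
\end{equation}
In \eqref{twisted} we always take $f$ smooth with $f>-f_0$, where $f_0=\csc(\theta)\csc^{n-1}(\frac{\theta}{n-1})$.

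On compact manifolds the cone condition governs solvability \cite{cjy}, and it can be tested numerically. Work of Chen \cite{chen} led to the following result.

\begin{prop}[\cite{clt}, \cite{ballal}]\label{known}
Let $M$ be projective and let $\omega_0$ be a closed real $(1,1)$-form. Suppose that
\[
\int_V\Re(\omega_0+\sqrt{-1}\chi)^k-\cot(\theta)\,\Im(\omega_0+\sqrt{-1}\chi)^k
\]
is positive for every subvariety $V$ of dimension $k<n$, and is zero for $V=M$ and $k=n$. Then $[\omega_0]$ contains a form in $\Gamma_{\chi,\theta}$, and it contains a smooth solution of \eqref{dhym}.
\end{prop}

Ballal \cite{ballal} also treats the twisted equation, and the criterion has since been extended to a large class of Hessian type equations \cite{cnx,flzz}. The a priori estimates behind Proposition \ref{known} are global. They begin with the maximum principle on all of $M$, and the blow-up arguments which complete them use Liouville theorems for functions whose Laplacian is already known to be bounded.

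The mirror equation has a complete local theory. Entire solutions of the supercritical special Lagrangian equation are quadratic polynomials \cite{yuan}, and continuous weak solutions are smooth \cite{wy}. Both statements are false for \eqref{dhym}. Deciding what should replace them is an old problem already for $n=2$, where \eqref{dhym} becomes, after subtracting $\cot(\theta)\chi$ from $\omega$, the complex Monge--Amp\`ere equation
\begin{equation}\label{ma}
\det(u_{i\bar j})=f,\qquad f>0.
\end{equation}
We show that the cone condition is what is needed locally as well. Throughout, a weak solution is a current $\omega=\ddb u$ whose local potential $u$ is a continuous viscosity solution (Definition \ref{def:weak}). Smooth solutions are weak solutions.

\begin{thm}[Bernstein theorem for the dHYM equation]\label{bernstein}
Let $\chi$ be the Euclidean metric on $\C^n$, and let $\ddb u$ be a weak solution of \eqref{dhym}, or of \eqref{twisted} with $f$ constant. Suppose that
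\begin{equation}\label{growth}
-A(1+|z|^2)\leq\ul\leq u\leq A(1+|z|^2)
\end{equation}
for a constant $A$ and a $C^2$ function $\ul$ whose complex Hessian stays in a compact subset of $\Gamma_{\chi,\theta}$. Then $u$ is a polynomial of degree at most two.
\end{thm}

The proof uses little beyond convexity, and it gives the next theorem too.

\begin{thm}[Complex Monge--Amp\`ere and Hessian equations]\label{liouville}
Let $u$ be a continuous plurisubharmonic weak solution of $\det(u_{i\bar j})=1$ on $\C^n$. If
\[
A^{-1}|z|^2-A\leq u\leq A(1+|z|^2)
\]
for some $A>0$, then $u$ is a quadratic polynomial. The same holds for $k$-subharmonic solutions of $\sigma_k(u_{i\bar j})=1$, $2\leq k\leq n$.
\end{thm}

\begin{coro}\label{flat}
A Ricci-flat K\"ahler metric on $\C^n$ with a potential comparable to $1+|z|^2$ has constant coefficients.
\end{coro}

Theorem \ref{liouville} answers the well-known question of whether the J\"orgens--Calabi--Pogorelov theorem has a complex version under quadratic growth. The earlier results known to us assume in addition that the second derivatives are bounded \cite{rs}, that $u$ differs from a quadratic solution by $o(|z|^2)$ \cite{wang2}, or that the metric $\ddb u$ is complete \cite{ls}.

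We next turn to regularity.

\begin{thm}[Optimal interior regularity]\label{regular}\
\begin{enumerate}
\item[(a)] On any K\"ahler manifold, a weak solution of \eqref{dhym} with local potentials of class $C^{1,\alpha}$, for some $\alpha>0$, is smooth.
\item[(b)] If $f$ is smooth and positive, a weak solution of \eqref{ma} of class $C^{1,\alpha}$, for some $\alpha>1-2/n$, is smooth.
\end{enumerate}
\end{thm}

Part (a) fails for Lipschitz potentials in every dimension, and part (b) fails at $\alpha=1-2/n$ (read as Lipschitz when $n=2$). Part (b) is the complex version of a theorem of Urbas \cite{urbas}. B\l ocki and Dinew \cite{bd} proved its Sobolev counterpart, with $u\in W^{2,p}$ and $p>n(n-1)$. Li, Li and Zhang \cite{llz} treated $\alpha$ sufficiently close to $1$, allowing $f$ to be only H\"older continuous.

Without any H\"older hypothesis we have the following estimate.

\begin{thm}[Interior estimate for the twisted equation]\label{interior}
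Let $\chi$, $f$ and a closed form $\omega_0\in\Gamma_{\chi,\theta}$ be smooth near $0\in\C^n$. For each $A>0$ there are constants $S>1$, $r_0>0$ and $C$ with the following property. If $r\leq r_0$, and $\omega_0+\ddb\phi$ is a weak solution of \eqref{twisted} on the ball $B_{Sr}$ with
\[
-Ar^2\leq\phi\leq A(r^2+|z|^2),
\]
then $\phi$ is smooth on $B_r$ and $|\ddb\phi|\leq C$ there. The same holds for \eqref{ma}, with $\omega_0$ any K\"ahler form.
\end{thm}

\begin{coro}\label{point}
A weak solution $\ddb u$ of \eqref{twisted} is smooth near a point $p$ if and only if $u$ is touched at $p$ from above by a $C^2$ function, and from below by a $C^2$ function $h$ with $\ddb h(p)\in\Gamma_{\chi,\theta}$.
\end{coro}

In Section \ref{sec:examples} we show that $\Gamma_{\chi,\theta}$ cannot be replaced by its closure in Theorem \ref{bernstein}. The same example shows that zero boundary values alone give no interior estimate for \eqref{ma}, in contrast with Pogorelov's estimate in the real case. We do not know whether the upper bounds on $u$ in Theorems \ref{bernstein} and \ref{liouville} can be dropped.

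Here is the idea of the proofs. As in \cite{bt,bd}, we replace $r^2\Delta u$ by $W=v-u$, where $v$ is an average of $u$ at scale $r$. The mean of $W$ is $O(r^2)$, and we want the same bound pointwise. By convexity, the function
\[
\Psi=(u-\ul)-N(W-\lambda)
\]
satisfies a measure estimate of Alexandrov--Bakelman--Pucci type whose constants do not depend on $N$. If $W$ exceeds $\lambda=Cr^2$ somewhere, we choose $N$ so that $\Psi$ dips slightly below zero. The measure estimate then forces $W>\lambda$ on a set of definite density, which contradicts the bound on the mean. The use of such measure estimates together with a subsolution goes back to the $C^0$ estimates of B\l ocki \cite{blocki2} and Sz\'ekelyhidi \cite{sz}. The new point is the free parameter $N$. In Theorem \ref{regular}, the function $\ul$ is an average of $u$ at a second scale.

\section{The cone condition and weak solutions}

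We write $Hh=(h_{i\bar j})$, so that $H|z|^2=I$ and $\Delta h=4\tr Hh$. Matrices are Hermitian unless stated otherwise. Positive constants $c,C$ may change from line to line.

\begin{defn}[Admissible sets]
A non-empty closed set $\K$ of $n\times n$ matrices is \emph{admissible} if
\begin{enumerate}
\item[(K1)] $\K$ is convex, and $\K+P\subset\K$ for every $P\geq0$;
\item[(K2)] $\{X\in\K:\tr X\leq t\}$ is compact for every $t$;
\item[(K3)] $\partial\K$ is a smooth hypersurface whose inward unit normal $\mathbf n_X$ is positive definite at every $X\in\partial\K$.
\end{enumerate}
\end{defn}

\begin{defn}[Weak solutions]\label{def:weak}
Let $(\K_x)$ be a family of admissible sets. A continuous function $u$ is a \emph{subsolution} if $Hh(x)\in\K_x$ whenever a $C^2$ function $h$ touches $u$ from above at $x$. It is a \emph{supersolution} if $Hh(x)\notin\inter\K_x$ whenever $h$ touches $u$ from below at $x$. It is a \emph{weak solution} of $Hu\in\partial\K_x$ if it is both.
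\end{defn}

The next definition is a quantitative form of the $\mathcal C$-subsolution condition of \cite{sz}.

\begin{defn}[Cone condition]
Let $\kappa,\Lambda>0$. A matrix $X$ satisfies the \emph{$(\kappa,\Lambda)$-cone condition} for $\K$ if $X-3\kappa I+P\in\inter\K$ for every $P\geq0$ with $\tr P\geq\Lambda$.
\end{defn}

For $2\leq k\leq n$, the Hessian equation corresponds to the set
\[
\{\sigma_1>0,\dots,\sigma_{k-1}>0,\ \sigma_k\geq1\}.
\]
Properties (K1) and (K3) are classical results of G\aa rding, and (K2) holds because $|X|^2=\sigma_1^2-2\sigma_2$. For $t>0$ and $P\geq0$ we have $\sigma_k(tI+P)\geq t^{k-1}\tr P$, so every positive definite matrix satisfies a cone condition. Equation \eqref{ma} corresponds to $\K_x=\{X>0:\det X\geq f(x)\}$. For this equation, weak solutions are the same as continuous pluripotential solutions \cite{egz}.

For the dHYM equation, put $\Gamma_\theta=\Gamma_{I,\theta}$ and $\theta_i=\arccot\lambda_i(X)$, and let
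\[
G(X)=\Re\det(X+\sqrt{-1}I)-\cot(\theta)\,\Im\det(X+\sqrt{-1}I)
=\frac{\sin(\theta-\sum_i\theta_i)}{\sin\theta}\prod_i\csc\theta_i .
\]
Define $\K^a=\{X\in\Gamma_\theta:G(X)\geq a\}$, and let $\K^a_\chi$ be the corresponding set with eigenvalues taken relative to $\chi$. Equation \eqref{twisted} corresponds to $\K_x=\K^{f(x)}_{\chi(x)}$. Note that $\K^0=\{\sum_i\theta_i\leq\theta\}$.

\begin{lem}\label{sets}
Let $a>-f_0$.
\begin{enumerate}
\item[(a)] $\K^a$ is admissible, and $\partial\K^a=\{X\in\Gamma_\theta:G(X)=a\}$.
\item[(b)] All matrices in a compact subset of $\Gamma_\theta$ satisfy a common cone condition for $\K^a$.
\item[(c)] $\K^a+\epsilon I\subset\K^{a+\epsilon^n}$ for $\epsilon>0$. If $0<\epsilon<1$ and $(1-\epsilon)\chi'\leq\chi\leq(1+\epsilon)\chi'$, then $\K^a_\chi+C\epsilon\chi'\subset\K^a_{\chi'}$, with $C$ locally uniform in $a$.
\end{enumerate}
\end{lem}

\begin{proof}
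As a function of the eigenvalues, $G$ is affine in each variable. Its derivative in a non-empty set of distinct variables is given by the same formula in the remaining ones. All these derivatives are therefore positive on $\Gamma_\theta$, and the one of order $n$ equals $1$.

(a) On $\partial\Gamma_\theta$ we have $\sum_{i<n}\theta_i=\theta$. Since $\log\csc$ is convex, this gives
\[
G=-\csc\theta\prod_{i<n}\csc\theta_i\leq-f_0 .
\]
Hence $\K^a$ is closed and has the stated boundary. Stability under adding $P\geq0$ and (K3) follow from the signs of the derivatives. Property (K2) follows from $\lambda_1>\cot\theta$.

For convexity we use a theorem of Lin \cite[Theorem 3.1]{lin}; the case $a=0$ is in \cite{yuan}. Let $g$ be a monic polynomial of degree $n$ such that $g,g',\dots,g^{(n-1)}$ have largest real roots $t_0>t_1\geq\dots\geq t_{n-1}$. Let $\tilde g$ be the symmetric multi-affine polynomial with $\tilde g(t,\dots,t)=g(t)$. The theorem says that the component of $\{\tilde g>0\}$ containing $(t,\dots,t)$ for large $t$ is convex.

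For $g(t)=G(tI)-a$ we have $t_j=\cot(\theta/(n-j))$ for $j\geq1$, and $g(t_1)=-f_0-a<0$, so the theorem applies. The set $\Gamma_\theta\cap\{G>a\}$ is connected, and it is open and closed in $\{G>a\}$. So it is the component in question. A symmetric convex set of eigenvalues defines a convex set of matrices, which proves (a).

(b) Choose $\kappa$ so that the matrices $X-3\kappa I$ still lie in a compact subset of $\Gamma_\theta$. Adding $P\geq0$ raises the ordered eigenvalues by a total of $\tr P$. Hence $G(X-3\kappa I+P)\geq c\tr P-C$.

(c) Taylor expansion gives $G(X+\epsilon I)\geq G(X)+\epsilon^n$ on $\Gamma_\theta$. Now let $X\in\K_\chi^a$ have eigenvalues $\lambda_i$ relative to $\chi$. As $X-\cot(\theta)\chi>0$, the min-max principle shows that its eigenvalues relative to $\chi'$ are at least $(1-\epsilon)\lambda_i-2\epsilon|\cot\theta|$. Choose $b>0$ with $bI\in\K^a$. By convexity, the numbers $(1-\epsilon)\lambda_i+\epsilon b$ are the eigenvalues of an element of $\K^a$. So we may take $C=b+2|\cot\theta|$.
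\end{proof}

Fix a smooth radial function $\eta\geq0$ of integral $1$ which is compactly supported in $B_1$ and positive on $B_{1/2}$. Put $\eta_r(y)=r^{-2n}\eta(y/r)$. For a continuous subharmonic function $w$, Green's formula gives
\begin{equation}\label{green}
w*\eta_r-w=g_r*\Delta w,\qquad c\,r^{2-2n}\mathbf 1_{B_{r/4}}(y)\leq g_r(y)\leq C|y|^{2-2n}\mathbf 1_{B_r}(y).
\end{equation}
In particular $\int g_r\leq Cr^2$.

\begin{lem}\label{mollify}
Let $u$ be a subsolution for $(\K_y)$ on $B_r(x)$. Suppose that $\K_y+\epsilon I\subset\K$ for all $y\in B_r(x)$, with $\K$ admissible. Then $H(u*\eta_r)(x)+\epsilon I\in\K$.
\end{lem}

\begin{proof}
For $X\in\partial\K$, the inequality $\tr(\mathbf n_X(Hu+\epsilon I-X))\geq0$ holds in the viscosity sense. After a linear change of variables, it says that $u$ minus a quadratic polynomial is subharmonic. So it holds in the sense of distributions and is preserved by convolution. Finally, $\K$ is the intersection of its supporting half-spaces.
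\end{proof}

The following lemma is standard. The extension of the operator in its proof follows \cite{wang1}.

\begin{lem}\label{bounded}
Let $\K$ be admissible.
\begin{enumerate}
\item[(a)] Let $\K_x=g(x)\K g(x)^*$, where $g$ is a smooth map to $GL_n(\C)$. Every weak solution with $Hu\in L^\infty$ is smooth.
\item[(b)] Let $u$ be a weak solution of $Hu\in\partial\K$ on $\C^n$ with $|u|\leq A(1+|z|^2)$. If $u*\eta_r-u\leq Cr^2$ for all $r\leq1$, then $u$ is a polynomial of degree at most two.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We have $u\in W^{2,p}_{loc}$ for all $p<\infty$. So $u$ is twice differentiable almost everywhere, and $g^{-1}(Hu)(g^*)^{-1}$ lies almost everywhere in a compact set $L\subset\partial\K$. The function
\[
F(Y)=\min_{X\in L}\tr(\mathbf n_X(Y-X))
\]
is concave and vanishes on $L$. By (K3), $F(g^{-1}(Hu)(g^*)^{-1})=0$ is a concave, uniformly elliptic equation for the real Hessian. The function $u$ is a strong solution, and hence a viscosity solution. The Evans--Krylov and Caffarelli estimates \cite[Theorems 6.6 and 8.1]{cc} give $u\in C^{2,\alpha}$ for some $\alpha>0$. Schauder theory for the original equation then gives smoothness.

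(b) Dividing by $r^2$ and letting $r\to0$ gives $\Delta u\leq C$. By Lemma \ref{mollify} and (K2), $Hu$ is bounded. So $u$ solves $F(Hu)=0$ as in (a), and the Evans--Krylov estimate gives
\[
[D^2u]_{C^\alpha(B_R)}\leq CR^{-2-\alpha}\Big(\sup_{B_{2R}}|u|+R^2\Big).
\]
The right side tends to $0$ as $R\to\infty$.
\end{proof}

\section{The measure estimate and entire solutions}

We begin with a version of the sliding paraboloid argument; compare \cite[Lemma 2.1]{savin}.

\begin{lem}\label{abp}
Let $\kappa,\Lambda,s>0$ and $\delta=\kappa/100$. Let $\Psi$ be continuous on $\overline B_{3s}$, and suppose that for $x\in B_{3s}$ and $h\in C^2$,
\begin{equation}\label{P}
h\text{ touches }\Psi\text{ from below at }x,\quad Hh(x)\geq-2\kappa I\quad\Longrightarrow\quad\tr Hh(x)\leq\Lambda .
\end{equation}
If $\Psi\geq-5\delta s^2$ on $\overline B_{2s}$, and $\Psi(x_0)\leq-\delta s^2/2$ for some $x_0\in\overline B_s$, then
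\[
|\{\Psi<0\}\cap B_{2s}|\geq\big(40(1+\Lambda/\kappa)\big)^{-2n}|B_{2s}|.
\]
\end{lem}

\begin{proof}
Consider the inf-convolution
\[
\Psi_\tau(x)=\min_{x'\in\overline B_{3s}}\big(\Psi(x')+|x-x'|^2/\tau\big).
\]
It is semiconcave, it is at most $\Psi$, and it converges uniformly to $\Psi$ as $\tau\to0$. Property \eqref{P} is invariant under translations, so $\Psi_\tau$ satisfies it in $B_{2s}$ for small $\tau$. Fix such a $\tau$ with $\Psi-\Psi_\tau\leq\delta s^2/8$.

For $y\in\overline B_{s/20}(x_0)$, minimize $\Psi_\tau(x)+\kappa|x-y|^2$ over $\overline B_{2s}$. The value at $x_0$ is at most $-\delta s^2/4$. On $\partial B_{2s}$ the value is at least $-6\delta s^2+0.9\kappa s^2>0$. So the set $E$ of all minimum points, as $y$ varies, is a compact subset of $\{\Psi<0\}\cap B_{2s}$.

At points of $E$, the function $\Psi_\tau$ is touched from both sides by paraboloids of fixed openings. Hence $y=x+\nabla\Psi_\tau(x)/(2\kappa)$ is a Lipschitz map of $E$ onto $\overline B_{s/20}(x_0)$. At almost every point of $E$, the function $\Psi_\tau$ is twice differentiable and its real Hessian is at least $-2\kappa\,\mathrm{Id}$, so $H\Psi_\tau\geq-\kappa I$. Apply \eqref{P} to the Taylor polynomial at such a point, minus a small multiple of the squared distance. This gives $\Delta\Psi_\tau\leq4\Lambda$.

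The differential of the map $x\mapsto y$ is thus a non-negative symmetric matrix of trace at most $2n+2\Lambda/\kappa$. Its determinant is at most $(1+\Lambda/\kappa)^{2n}$, and the area formula finishes the proof.
\end{proof}

All four theorems rest on the next proposition. Given $\ell>0$, we write
\[
Q(z)=\ell^2+|z|^2,\qquad D_t=\{Q\leq t^2\}.
\]

\begin{prop}[Main estimate]\label{main}
Let $0<\ell\leq S$. Let $u$ be a supersolution for a family $(\K_x)$ near $D_S$, let $\ul$ and $v$ be $C^2$ functions, and put $W=v-u$. Suppose that the following hold on $D_S$, with $\epsilon\geq0$ and $A,b,m>0$.
\begin{enumerate}
\item[(i)] $H\ul(x)$ satisfies the $(\kappa,\Lambda)$-cone condition for $\K_x$, and $0\leq u-\ul\leq A\kappa Q$.
\item[(ii)] $Hv(x)+\epsilon I\in\K_x$.
\item[(iii)] $W\leq bQ$, and $\int_{B_t}W_+\leq m|B_t|$ whenever $t\geq\ell$ and $B_t\subset D_S$.
\end{enumerate}
Then on $D_S$,
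\[
W\leq2\big(40(1+\Lambda/\kappa)\big)^{2n}m+CQ\Big(\epsilon+b\,(Q/S^2)^\beta\Big),
\]
where $C$ and $\beta>0$ depend only on $A$.
\end{prop}

\begin{proof}
Put
\[
\rho=u-\ul,\qquad\delta=\frac{\kappa}{100},\qquad\gamma=\frac1{200A+2},\qquad\lambda=2\big(40(1+\Lambda/\kappa)\big)^{2n}m .
\]
For $\ell\leq t\leq S$ define
\[
a(t)=\max_{D_t}\frac{(W-\lambda)_+}{\rho+\delta Q}.
\]
This function is non-decreasing and at most $b/\delta$. We claim that
\begin{equation}\label{decay}
a(t)\leq\max\{\epsilon/\kappa,\ (1-\gamma)a(4t)\}\qquad\text{for }\ell\leq t\leq S/4 .
\end{equation}

Suppose that this fails for some $t$. Put $N=1/a(4t)$, so that $N\epsilon\leq\kappa$, and let
\[
\Psi=\rho-N(W-\lambda)=(1+N)u-\ul-Nv+N\lambda .
\]
By the definition of $N$, we have $\Psi\geq-\delta Q$ on $D_{4t}$. At a point $x_0\in D_t$ where $a(t)$ is attained, $N(W-\lambda)\geq(1-\gamma)(\rho+\delta Q)$. Hence
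\[
\Psi(x_0)\leq\gamma\rho(x_0)-(1-\gamma)\delta Q(x_0)\leq-\tfrac12\delta Q(x_0).
\]
Let $s=Q(x_0)^{1/2}\in[\ell,t]$. Then $x_0\in\overline B_s$, the ball $\overline B_{3s}$ lies in $D_{4t}$, and $Q\leq5s^2$ on $\overline B_{2s}$.

We now verify \eqref{P}. Let $h$ touch $\Psi$ from below at $x$, with $Hh(x)\geq-2\kappa I$. Up to a constant, $(h+\ul+Nv)/(1+N)$ touches $u$ from below at $x$. Since $u$ is a supersolution,
\[
\frac N{1+N}(Hv+\epsilon I)+\frac1{1+N}(H\ul+Hh-N\epsilon I)\notin\inter\K_x .
\]
By (ii) and convexity, $H\ul+Hh-N\epsilon I\notin\inter\K_x$. This matrix equals $H\ul-3\kappa I+P$, where
\[
P=Hh+(3\kappa-N\epsilon)I\geq Hh+2\kappa I\geq0.
\]
The cone condition gives $\tr Hh\leq\tr P<\Lambda$, as required.

Lemma \ref{abp} therefore applies. Since $\rho\geq0$, we have $W>\lambda$ wherever $\Psi<0$. Hence
\[
\int_{B_{2s}}W_+\geq\lambda\big(40(1+\Lambda/\kappa)\big)^{-2n}|B_{2s}|=2m|B_{2s}|,
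\]
which contradicts (iii). This proves \eqref{decay}.

Define $\beta$ by $16^{-\beta}=1-\gamma$. Iterating \eqref{decay} gives
\[
a(t)\leq\frac\epsilon\kappa+\frac{2b}\delta\Big(\frac tS\Big)^{2\beta}.
\]
At a point $x\in D_S$, take $t=Q(x)^{1/2}$ and use $\rho+\delta Q\leq(A+1)\kappa Q$.
\end{proof}

\begin{prop}[Entire solutions]\label{entire}
Let $\K$ be admissible, and let $u$ be a weak solution of $Hu\in\partial\K$ on $\C^n$. Suppose that \eqref{growth} holds for a $C^2$ function $\ul$ such that $H\ul$ satisfies a fixed cone condition for $\K$ at every point. Then $u$ is a polynomial of degree at most two.
\end{prop}

\begin{proof}
Take $\ell=1$ and $v=u*\eta_r$, with $r\leq1$. By Lemma \ref{mollify}, hypothesis (ii) of Proposition \ref{main} holds with $\epsilon=0$. By \eqref{growth}, we have $0\leq u-\ul\leq2AQ$ and $W\leq4AQ$.

By (K2), the function $w=u+C_0|z|^2$ is subharmonic for some $C_0>0$. Integrating against a cut-off function gives $(\Delta w)(B_{2t})\leq Ct^{2n}$ for $t\geq1$. So \eqref{green} gives
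\begin{equation}\label{mean}
W\geq-Cr^2,\qquad\int_{B_t}W_+\leq\int_{B_t}(w*\eta_r-w)\leq Cr^2|B_t|\quad(t\geq1).
\end{equation}
Thus Proposition \ref{main} applies for every $S$, with $m=Cr^2$. Letting $S\to\infty$, we get $u*\eta_r-u\leq Cr^2$ on $\C^n$, with $C$ independent of $r$. Now apply Lemma \ref{bounded}(b).
\end{proof}

Theorem \ref{bernstein} follows from Proposition \ref{entire} and Lemma \ref{sets}. Theorem \ref{liouville} follows on taking $\ul=A^{-1}|z|^2-A$.

\begin{proof}[Proof of Corollary \ref{flat}]
Let $u$ be the potential. Ricci-flatness gives $\det Hu=|h|^2$ for an entire function $h$. By the Chern--Levine--Nirenberg inequality, $\int_{B_R}|h|^2\leq CR^{2n}$ for $R\geq1$. Hence $h$ is bounded, and so constant. Theorem \ref{liouville} applies to a multiple of $u$.
\end{proof}

\section{Proof of Theorem \ref{regular}}

We work in a chart, near $\overline B_1$, and we may assume that $\alpha<1$. Here $\K_x$ is $\K^0_{\chi(x)}$ in case (a) and $\{X>0:\det X\geq f(x)\}$ in case (b). Constants may depend on the equation and on $\|u\|_{C^{1,\alpha}}$. The matrices in $\K_x$ are uniformly bounded below, so we can choose $C_0>0$ such that $w=u+C_0|z|^2$ satisfies $Hw\geq I$. Put
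\[
\mu=\Delta w,\qquad\nu(x,r)=r^{2-2n}\mu(B_r(x))\geq cr^2 .
\]

We first construct the function $v$ of Proposition \ref{main}. In case (a) we average in normal coordinates, in the manner of Demailly \cite{dem}.

\begin{lem}\label{average}
For small $r$ there are smooth functions $v_r$ on $B_{7/8}$ such that
\begin{gather}
Hv_r(x)+C\nu(x,Cr)I\in\K_x,\label{av1}\\
v_r(x)-u(x)\geq c\,\nu(x,cr)-Cr^2,\qquad\int_{B_{7/8}}(v_r-u)_+\leq Cr^2 .\label{av2}
\end{gather}
\end{lem}

\begin{proof}
In case (a), let $z\mapsto E_x(z)$ be holomorphic normal coordinates for $\chi$ centered at $x$, depending smoothly on $x$. They can be taken to be quadratic polynomials in $z$. In case (b), let $E_x(z)=z-x$. Define
\[
v_r(x)=\int u(E_x^{-1}(y))\,\eta_r(y)\,dy .
\]
Changing variables to $z=E_x^{-1}(y)$ shows that $v_r$ is smooth.

The function $w\circ E_x^{-1}$ is plurisubharmonic, so its Laplacian lies between two constant multiples of the push-forward of $\mu$. By \eqref{green},
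\[
c\,\nu(x,cr)-Cr^2\leq v_r(x)-u(x)\leq C\int_{B_{Cr}(x)}|z-x|^{2-2n}\,d\mu(z).
\]
This gives \eqref{av2}.

We prove \eqref{av1} first in case (b). For every $Y>0$ with $\det Y=1$, we have $\tr(YHu)\geq nf^{1/n}$ in the viscosity sense, and hence in the sense of distributions. Convolving gives $\det(Hv_r)^{1/n}\geq f^{1/n}*\eta_r\geq f^{1/n}-Cr^2$. By Minkowski's inequality,
\begin{equation}\label{mink}
H(u*\eta_r)(x)+Cr^2I\in\K_x .
\end{equation}

In case (a), fix a point $p$ and express everything in the coordinates $\xi=E_p(z)$. There $\chi=I+O(|\xi|^2)$, so Lemmas \ref{sets}(c) and \ref{mollify} give
\begin{equation}\label{normal}
H(u*\eta_r)(0)+Cr^2I\in\K^0 .
\end{equation}
It remains to compare $v_r$ with $u*\eta_r$.

Let $T(\xi,\xi')$ denote the chosen normal coordinates centered at $\xi$, evaluated at $\xi'$. Consider the Taylor expansion of $T$ in $\xi'-\xi$. Since $\chi(\xi)=I+O(|\xi|^2)$, the linear part is a unitary matrix $U(\xi)$ times $I+O(|\xi|^2)$. The coefficients of the quadratic part are determined by the Christoffel symbols at $\xi$, which are $O(|\xi|)$. Hence
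\[
T(\xi,\xi')=U(\xi)\big(\xi'-\xi+R(\xi,\xi')\big),
\]
where $R$ is smooth and $R=O((|\xi|+|\xi'|)^3)$, uniformly in $p$.

The function $v_r-u*\eta_r$ is the integral of $u(\xi')$ against the kernel
\[
k(\xi,\xi')=\eta_r(T(\xi,\xi'))\,|\det\partial_{\xi'}T|^2-\eta_r(\xi'-\xi).
\]
The factor $U$ drops out because $\eta$ is radial. On bounded sets, $r^{-1}R(r\,\cdot,r\,\cdot)$ is $O(r^2)$ together with all its derivatives. So the same is true of $r^{2n}k(r\,\cdot,r\,\cdot)$. It follows that the second $\xi$-derivatives of $k$ at $\xi=0$ are bounded by $Cr^{-2n}$, and they are supported in $B_{2r}$. Both averages reproduce pluriharmonic functions. Therefore, for any pluriharmonic $h$ on $B_{2r}$,
\begin{equation}\label{compare}
|H(v_r-u*\eta_r)(0)|\leq Cr^{-2n}\int_{B_{2r}}|u-h| .
\end{equation}

Let $V$ be the total variation of $Hu$ on $B_{4r}$. We can choose $h$ so that the integral in \eqref{compare} is at most $Cr^2V$. To see this, scale to $r=1$ and subtract from $u$ the Newtonian potential of $(\Delta u)|_{B_4}$, whose $L^1(B_4)$ norm is at most $CV$. The remainder is harmonic. Its complex Hessian is harmonic too, and is bounded by $CV$ as a distribution of order two. So each derivative of this Hessian is bounded by a multiple of $V$ on $B_3$, and the $\partial\bar\partial$-lemma on the ball provides $h$.

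Since $Hw\geq I$, we have $V\leq C\mu(B_{Cr}(p))$. The right side of \eqref{compare} is thus at most $C\nu(p,Cr)$. Together with \eqref{normal}, this proves \eqref{av1}.
\end{proof}

Next we construct $\ul$. This is the only place where the hypothesis on $\alpha$ is used.

\begin{lem}\label{barrier}
There is a constant $K_0$ with the following property. For every small $\ell>0$ there are $\kappa,\Lambda>0$ with $\Lambda/\kappa\leq\ell^{-K_0}$, and a smooth function $\ul$ on $B_{7/8}$, such that $0\leq u-\ul\leq\kappa\ell^2$ and $H\ul(x)$ satisfies the $(\kappa,\Lambda)$-cone condition for $\K_x$.
\end{lem}

\begin{proof}
For small $\sigma$ put $\ul=u*\eta_\sigma-C_1\sigma^{1+\alpha}$, with $C_1$ chosen so that
\[
0\leq u-\ul\leq2C_1\sigma^{1+\alpha}.
\]
We have $|H\ul|\leq CL$, where $L=\sigma^{\alpha-1}$.

In case (a), Lemmas \ref{sets}(c) and \ref{mollify} give $X=H\ul(x)+C\sigma I\in\K_x$. The smallest angle of $X$ relative to $\chi(x)$ is at least $c/L$, so the other $n-1$ angles have sum at most $\theta-c/L$. Take $\kappa=c'/L$ with $c'$ small. Since $\sigma=o(1/L)$ and $\arccot$ is $1$-Lipschitz, the corresponding sum for $H\ul-3\kappa I$ is at most $\theta-c/(2L)$. Adding $P\geq0$ does not increase this sum. If $\tr P\geq\Lambda=C'L$ with $C'$ large, the smallest angle becomes less than $c/(2L)$. This is the cone condition.

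In case (b), \eqref{mink} gives $X=H\ul(x)+C\sigma^2I\in\K_x$, and hence $X\geq cL^{1-n}I$. Since $(1-\alpha)(n-1)<2$, we have $\sigma^2=o(L^{1-n})$. So $H\ul-3\kappa I\geq X/2$ for $\kappa=c'L^{1-n}$ with $c'$ small. For $P\geq0$,
\[
\det(X/2+P)\geq2^{1-n}\det(X)\tr(X^{-1}P)\geq c\tr(P)/L .
\]
So we may again take $\Lambda=C'L$.

Define $\ell$ by $\kappa\ell^2=2C_1\sigma^{1+\alpha}$. Then $\ell^2$ is a constant multiple of $\sigma^{2\alpha}$ in case (a), and of $\sigma^{n\alpha-n+2}$ in case (b). Both exponents are positive. So every small $\ell$ arises, and $\Lambda/\kappa$ is bounded by a power of $1/\ell$.
\end{proof}

We can now prove Theorem \ref{regular}. Fix a small $r$, and for $1/4\leq t\leq3/4$ set
\[
\Phi(t)=r^2+\sup_{B_t}(v_r-u)_+ .
\]
Let $x\in B_t$, and suppose that $C_2r\leq d$ and $t+2d\leq3/4$, where $C_2$ is a large constant. A ball of radius $Cr$ is covered by a bounded number of balls of radius $cr$. So \eqref{av2} gives $\nu(\cdot,Cr)\leq C\Phi(t+2d)$ on $B_d(x)$.

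For small $\ell\leq d$, we apply Proposition \ref{main} centered at $x$, with $v=v_r$ and with $\ul$ from Lemma \ref{barrier}. By Lemma \ref{average}, we may take
\[
S=d,\qquad A=1,\qquad\epsilon=C\Phi(t+2d),\qquad b=\ell^{-2}\Phi(t+2d),\qquad m=Cr^2\ell^{-2n}.
\]
We evaluate the conclusion at the center, where $Q=\ell^2$, and take the supremum over $x$. This gives
\[
\Phi(t)\leq C\ell^{-K}r^2+C\big(\ell^2+(\ell/d)^{2\beta}\big)\Phi(t+2d),
\]
where $K\geq2$ and $C$ are independent of $r,t,d,\ell$. Taking $\ell$ to be a small fixed multiple of $d$, we obtain
\[
\Phi(t)\leq Cd^{-K}r^2+2^{-K-1}\Phi(t+2d).
\]

We iterate this with $t_0=1/4$, $d_j=2^{-j-3}$ and $t_{j+1}=t_j+2d_j$, stopping at the first index $J$ with $d_J<C_2r$. Then
\[
\Phi(1/4)\leq Cr^2\sum_{j<J}2^{-j}+2^{-J(K+1)}\Phi(3/4)\leq Cr^2 .
\]
By \eqref{av2}, $\mu(B_{cr}(x))\leq Cr^{2n}$ for all $x\in B_{1/4}$ and all small $r$. Hence $\mu$ has bounded density on $B_{1/4}$, and $Hu$ is bounded there. Lemma \ref{bounded}(a) shows that $u$ is smooth on $B_{1/4}$. \qed

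\section{Proof of Theorem \ref{interior}}

We use Savin's small perturbation theorem \cite[Theorem 1.1]{savin} in the following form. Let $F(Y,x)$ be defined for real symmetric matrices $Y$ and for $x$ in a ball. Suppose that $F$ is non-decreasing in $Y$, that $F(0,x)=0$, and that $F$ is uniformly elliptic with bounded $C^2$ norm on $\{|Y|\leq1\}$. Then every viscosity solution of $F(D^2w,x)=0$ with sufficiently small supremum norm is bounded in $C^{2,\alpha}$ on the concentric ball of half the radius. The constants depend only on the stated data.

Let $\K_x$ be the sets defining the equation. By Lemma \ref{sets}(c), or by Minkowski's inequality in the case of \eqref{ma}, there are numbers $\epsilon_j\to0$ with
\begin{equation}\label{close}
\K_x+\epsilon_jI\subset\K_{x'}\qquad\text{for }x,x'\in B_{1/j}.
\end{equation}
Write $\omega_0=\ddb\phi_0$ with $\phi_0=O(|z|^2)$.

Suppose that the theorem fails. Then for each large $j$ there is a counterexample $\phi_j$ with $S=C=j$ and $r=r_j\leq j^{-2}$. On $B_j$ put
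\[
u_j(z)=r_j^{-2}(\phi_0+\phi_j)(r_jz),\qquad\ul_j(z)=r_j^{-2}\phi_0(r_jz)-A .
\]
The function $u_j$ is a weak solution for the family $\K_{r_jz}$, and \eqref{growth} holds on $B_j$ with a constant independent of $j$. The matrix $\omega_0(0)$ satisfies a cone condition for $\K_0$. By \eqref{close}, $H\ul_j(z)$ satisfies a fixed cone condition for $\K_{r_jz}$ when $j$ is large.

Fix $\sigma\leq1$ and take $v=u_j*\eta_\sigma$. By Lemma \ref{mollify} and \eqref{close}, hypothesis (ii) of Proposition \ref{main} holds with $\epsilon=\epsilon_j$. The bounds \eqref{mean} hold as before, for $t\leq j/4$. We apply Proposition \ref{main} with $\ell=1$ and $S=j/4$. For every compact set $L\subset\C^n$, we find
\[
\limsup_{j\to\infty}\ \sup_L|u_j*\eta_\sigma-u_j|\leq C\sigma^2,
\]
with $C$ independent of $L$ and $\sigma$.

For fixed $\sigma$, the functions $u_j*\eta_\sigma$ are locally uniformly bounded and equicontinuous. Hence a subsequence of $u_j$ converges locally uniformly to a function $q$. The limit is a weak solution of $Hq\in\partial\K_0$ with quadratic growth, and $q*\eta_\sigma-q\leq C\sigma^2$. By Lemma \ref{bounded}(b), $q$ is a polynomial of degree at most two.

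Let $F(X,x)=\max\{t:X-tI\in\K_x\}$. By the implicit function theorem, $F$ is smooth and its derivative in $X$ is positive definite. Our weak solutions are exactly the viscosity solutions of $F=0$. Since $r_j\to0$, the implicit function theorem in H\"older spaces gives solutions of
\[
F(Hq_j,r_jz)=0\ \text{ in }B_4,\qquad q_j=q\ \text{ on }\partial B_4,
\]
with $q_j\to q$ in $C^4(\overline B_4)$. The functions $w_j=u_j-q_j$ solve $F(Hq_j+Hw_j,r_jz)=0$ and tend uniformly to $0$.

By Savin's theorem, $u_j$ is bounded in $C^{2,\alpha}(B_2)$ for large $j$, and it is smooth there by Schauder theory. This contradicts the choice of $\phi_j$. \qed

\begin{proof}[Proof of Corollary \ref{point}]
If $u$ is smooth, it serves as both touching functions. For the converse, take $p=0$. Let $\phi_0$ be the second order Taylor polynomial of $h$ minus a small multiple of $|z|^2$. Then $\ddb\phi_0\in\Gamma_{\chi,\theta}$ near $0$. The two touching functions have the same $1$-jet at $0$, so $0\leq u-\phi_0\leq A|z|^2$ near $0$ for some $A$. Now apply Theorem \ref{interior} with $r$ small.
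\end{proof}

\section{Examples}\label{sec:examples}

Let $u(z_1,z_2)$ be a smooth plurisubharmonic solution of $\det Hu=1$ in two variables, and put $\theta'=\theta/(n-1)$. Then
\begin{equation}\label{lift}
\hat u=\cot(\theta')|z|^2+\csc(\theta')\,u(z_1,z_2)
\end{equation}
solves \eqref{dhym} in $n$ variables. Indeed, the two angles coming from $z_1,z_2$ add up to $\theta'$, and each of the others equals $\theta'$.

The exponent in Theorem \ref{regular}(b) is optimal by B\l ocki's example \cite{bl1}, which is a multiple of
\[
(1+|z_1|^2)(|z_2|^2+\dots+|z_n|^2)^{1-1/n}.
\]
In two variables this is $u=2(1+|z_1|^2)|z_2|$. The corresponding function $\hat u$ is locally Lipschitz but not $C^1$, and it solves \eqref{dhym} where $z_2\neq0$. On $\{z_2=0\}$, no $C^2$ function touches $\hat u$ from above. If $h$ touches it from below there, then $Hh\leq\cot(\theta')I$ along that hyperplane, so $Hh\notin\Gamma_\theta$. Thus $\hat u$ is a weak solution, and Theorem \ref{regular}(a) is optimal too.

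Our last example is the Taub--NUT metric in logarithmic coordinates.

\begin{prop}\label{nut}\
\begin{enumerate}
\item[(a)] There is a smooth plurisubharmonic solution of $\det Hu=1$ on $\C^2$ which is not a polynomial and satisfies $0\leq u\leq C(1+|z|^2)$.
\item[(b)] There are uniformly bounded domains $\Omega_s\supset B_{1/10}$ in $\C^2$, and smooth plurisubharmonic solutions $U_s$ of $\det HU_s=1$ on $\overline\Omega_s$, such that
\[
U_s|_{\partial\Omega_s}=0,\qquad-2\leq U_s\leq0,\qquad U_s|_{B_{1/10}}\leq-1/4,
\]
and the $U_s$ are not equicontinuous on any neighborhood of the origin.
\end{enumerate}
\end{prop}

\begin{proof}
We use LeBrun's potential \cite{leb}. Define $p,q\geq0$ by $|z_1|^2=pe^{p-q}$ and $|z_2|^2=qe^{q-p}$. These functions are smooth on $\C^2$, because $d=p-q$ is the unique solution of $d=|z_1|^2e^{-d}-|z_2|^2e^d$. Put
\[
\psi=p+q+\tfrac12(p^2+q^2).
\]
The gradient of $\psi$ in the variables $t_i=\log|z_i|^2$ is $(p+pq,\,q+pq)$. With respect to $(p,q)$, this gradient has Jacobian $1+p+q$, while $(t_1,t_2)$ has Jacobian $(1+p+q)/(pq)$. Since $pq=|z_1z_2|^2$, we get $\det H\psi=1$. As $H\psi(0)=I$, the function $\psi$ is plurisubharmonic.

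Let $u(w,\zeta)=\psi(e^w,\zeta e^{-w})$. The substitution has Jacobian $1$, so $\det Hu=1$. Writing $w=x+\sqrt{-1}y$, we have
\[
pq=|\zeta|^2,\qquad d+\log p=2x,\qquad u=\sqrt{d^2+4|\zeta|^2}+\tfrac12d^2+|\zeta|^2 .
\]
If $d\geq1$ then $p\geq1$, and if $d\leq-1$ then $p\leq|\zeta|^2$. Hence
\begin{equation}\label{dbound}
|d|\leq1+2|x|+2\log(1+|\zeta|).
\end{equation}
On $\{\zeta=0\}$ the function $u$ is positive and tends to $0$ as $x\to-\infty$. This proves (a).

Put $u_s(w,\zeta)=s^{-2}u(sw,s\zeta)$. From \eqref{dbound} and $p\leq|d|+|\zeta|$ we obtain, locally uniformly as $s\to\infty$,
\[
2x_+^2+|\zeta|^2-o(1)\leq u_s\leq2x^2+|\zeta|^2+o(1).
\]
Let $U_s=u_s-\Re(w^2)-2x-1/2$, and consider the set
\[
\{-1\leq x\leq3,\ |y|\leq2,\ |\zeta|\leq2\}.
\]
For large $s$, the function $U_s$ is at least $-2$ on this set and positive on its boundary, and it is at most $-1/4$ on $B_{1/10}$. Let $\Omega_s$ be the component of $\{U_s<0\}$ containing the origin.

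For $x<0$, the formulas above show that $u_s\to2x^2+|\zeta|^2$ if $\zeta\neq0$, while $u_s\to0$ if $\zeta=0$. So the pointwise limit is discontinuous in every neighborhood of the origin. This proves (b).
\end{proof}

Applying \eqref{lift} to the function in (a) gives a non-polynomial entire solution of \eqref{dhym}. It satisfies \eqref{growth} with $\ul=\cot(\theta')|z|^2$, whose complex Hessian lies on $\partial\Gamma_\theta$. So the strict cone condition is needed in Theorem \ref{bernstein}, in every dimension and for every supercritical phase.

\end{document}
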